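\documentclass[12pt,reqno]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\BZ{\mathbb Z}
\def\BQ{\mathbb Q}
\def\BK{\mathbb K}
\def\la{\langle}
\def\ra{\rangle}
\def\Sk{\mathcal S}
\def\calA{\mathcal A}
\def\calG{\mathcal G}
\def\wri{\mathrm{wr}}
\def\ep{\varepsilon}

\begin{document}

\title{A converse to the strong slope conjecture for state surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The strong slope conjecture predicts that the degree of the colored Jones polynomial records the boundary slope and Euler characteristic of some essential surface. We start instead from the surface. To each homogeneous Kauffman state of a knot diagram we attach a formal solution of the noncommutative $A$-ideal, and we prove that it is nonzero exactly when the state surface is essential. The slope and Euler characteristic of every such essential surface therefore appear in the Newton polygon of every nonzero element of the ideal. For an alternating diagram this covers all essential state surfaces. We also obtain linearly independent elements of the skein module of the knot exterior, one for each adequate homogeneous state.
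\end{abstract}

\maketitle

{\footnotesize
\tableofcontents
}

\section{Introduction}

\subsection{The slope conjecture and its converse}

According to the slope conjecture \cite{Ga1}, the quadratic term in the degree of the colored Jones polynomial is the boundary slope of an essential surface. Its strong form \cite{KT} relates the linear term to the Euler characteristic. Garoufalidis, Lee and van der Veen proved it for a large family of Montesinos knots \cite{GLV}. They proposed that it reflects a correspondence between surfaces and the terms of a state sum.

The degree sees only the ends of such a correspondence. A reduced alternating diagram may have exponentially many essential state surfaces, but the highest and lowest degrees record just the two checkerboard surfaces \cite{FKP}. A natural place to look for the others is a recursion for the colored Jones polynomial \cite{GL1}. Its Newton polygon may have many slopes, and the Jones slopes are among them \cite{Ga2}. The recursions that come from skein relations in the knot exterior form the noncommutative $A$-ideal of Frohman, Gelca and Lofaro \cite{FGL}. This suggests a converse to the strong slope conjecture: given an essential surface, does the $A$-ideal record its slope and its Euler characteristic?

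The classical version of this question has a negative answer. The slopes of the Newton polygon of the $A$-polynomial are boundary slopes \cite{CCGLS}, but some strict boundary slopes do not arise in this way \cite{CT}.

We answer the quantum question affirmatively for all of Ozawa's essential state surfaces \cite{Oz}, which are those of adequate homogeneous states. The surface need not be orientable, and its slope need not be a Jones slope.

\subsection{Our results}

Let $K\subset S^3$ be a knot with exterior $X$. We use the variable $v=A^{-1}$ of \cite{GLV} and put $\BK=\BQ(v)$. The meridian $\mu$ and the Seifert longitude $\lambda$ act on the Kauffman bracket skein module $\Sk(X)$ over $\BK$. Let $M$ and $L$ act on sequences by
\[
(Mf)(N)=v^{2N}f(N),\qquad (Lf)(N)=f(N+1).
\]
The \emph{$A$-ideal} $\calA_K$ is the left ideal of $\BK(M)\la L^{\pm1}\ra$ generated by the operators
\[
p(-M-M^{-1},-L-L^{-1}),
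\]
where $p$ is a noncommutative polynomial over $\BK$ such that $p(\mu,\lambda)\cdot\emptyset=0$ in $\Sk(X)$. This is the localized form of the peripheral ideal \cite{FG,FGL,Le}. It annihilates the colored Jones polynomial $J_{K,N}$, and it is nonzero by \cite[Corollary 1.7]{BD}.

Let $P=\sum_i a_i(M)L^i$ be nonzero and let $s\in\BZ$. Let $I_s$ be the set of indices at which $\deg_M a_i+si$ is maximal, and let $\alpha_i\in\BK$ be the leading coefficient of $a_i$. The \emph{edge polynomial} of $P$ at $s$ is
\[
P_s(t)=\sum_{i\in I_s}\alpha_i\,v^{si^2}t^i .
\]
We call $s$ a \emph{slope} of $P$ if $|I_s|\ge2$, that is, if $I_s$ spans a side of the Newton polygon. Adequate and homogeneous states are recalled in Section~\ref{sub.states}.

\begin{theorem}\label{thm.main}
Let $\sigma$ be an adequate homogeneous state of a diagram of $K$, whose state surface has boundary slope $s$ and Euler characteristic $\chi$. Then every nonzero $P\in\calA_K$ has $s$ as a slope, and
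\[
P_s\bigl(-(-v^2)^{\chi}\bigr)=0 .
\]
In particular, the order of $P$ is at least the number of distinct pairs $(s,\chi)$ that arise from adequate homogeneous states of diagrams of $K$.
\end{theorem}

The theorem applies to alternating, semi-adequate, homogeneous and strictly arborescent knots \cite{Oz}. Every state of an alternating diagram is homogeneous, so in that case it covers all essential state surfaces.

We deduce Theorem~\ref{thm.main} from the construction of a solution for each surface. Put $y=v^N$, so that $M=y^2$, and let
\[
\Omega=\BQ((v))\otimes_{\BK}\BQ((v^{-1})),\qquad
\mathbf e_\sigma=(-1)^{(\chi+1)(N-1)}v^{s(N^2-1)} .
\]
We treat $y$ and $\mathbf e_\sigma$ as formal symbols. The space $\mathbf e_\sigma\Omega((y^{-1}))$ is a module over $\BK(M)\la L^{\pm1}\ra$, in which $M$ multiplies by $y^2$ and
\begin{equation}\label{eq.L}
L^i\bigl(\mathbf e_\sigma f(y)\bigr)=(-1)^{(\chi+1)i}\,v^{si^2}M^{si}\,\mathbf e_\sigma f(v^iy).
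\end{equation}

\begin{theorem}\label{thm.solution}
For every homogeneous state $\sigma$ of a diagram of $K$ there is a $\BK$-linear map
\[
Z_\sigma:\Sk(X)\longrightarrow \mathbf e_\sigma\Omega((y^{-1})),
\]
given by an explicit state sum, with the following properties.
\begin{itemize}
\item[(a)] $Z_\sigma(\mu z)=-(M+M^{-1})Z_\sigma(z)$ and $Z_\sigma(\lambda z)=-(L+L^{-1})Z_\sigma(z)$.
\item[(b)] If $\sigma$ is adequate, then $Z_\sigma(\emptyset)=\mathbf e_\sigma(\tau_\sigma M^\chi+\text{lower powers of }y)$ with $\tau_\sigma\ne0$.
\item[(c)] If $\sigma$ is not adequate, then $Z_\sigma(\emptyset)=0$.
\end{itemize}
Thus $Z_\sigma(\emptyset)\ne0$ if and only if the state surface is essential.
\end{theorem}

The state surface in (b) is a Murasugi sum of checkerboard surfaces of alternating links. Up to normalization, $\tau_\sigma$ is a product of heads and tails of the colored Jones polynomials of these links; see \eqref{eq.tau}.

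The skein module also distinguishes states that have the same slope and Euler characteristic. Beside each crossing $x$, place a small unknot $o_x^\sigma$ that encircles both arcs of the $\sigma$-resolution. Let $z_\sigma\subset X$ be the union of these unknots.

\begin{theorem}\label{thm.rank}
As $\sigma$ ranges over the adequate homogeneous states of a fixed diagram of $K$, the links $z_\sigma$ are linearly independent over $\BK[\mu]$ in $\Sk(X)$. Hence the rank of $\Sk(X)$ over $\BK[\mu]$ is at least the number of these states.
\end{theorem}

\begin{example}
Consider the alternating pretzel knot $P(q_0,\dots,q_m)$, with $m$ even and all $q_i\ge3$ odd. For $I\subset\{0,\dots,m\}$ with $|I|\ne1$, change the Seifert state at every crossing of the twist regions indexed by $I$. The resulting state is adequate. Choosing the mirror image with positive crossings, we have $(s,\chi)=(0,1-m)$ for $I=\emptyset$, and otherwise
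\[
s=2\sum_{i\in I}q_i,\qquad \chi=2|I|-m-1-\sum_{i\in I}q_i .
\]
For $P(3,5,7)$, Theorem~\ref{thm.main} applies to the five pairs
\[
(0,-1),\quad(16,-7),\quad(20,-9),\quad(24,-11),\quad(30,-12).
\]
The degrees of the colored Jones polynomial give only the first and the last. In general Theorem~\ref{thm.rank} gives rank at least $2^{m+1}-m-1$, which for $P(3,\dots,3)$ is exponential in the crossing number.
\end{example}

The closest earlier constructions concern special states. For the all-$A$ and all-$B$ states, the relevant series are the stable limits of the colored Jones polynomial, studied by Armond \cite{Ar} and by Garoufalidis and L\^e \cite{GL2}. In that case \eqref{eq.tau} is the product formula of Armond and Dasbach \cite{AD}. For closures of homogeneous braids, Park's inverted state sum \cite{Pa} produces the series of Gukov and Manolescu \cite{GM}, which has slope $0$. His idea of summing crossings of the two signs in opposite directions has a counterpart in our two completions of $\BK$. Series for other sides of the Newton polygon were conjectured, and computed in examples, in \cite{EGG}. Detcherry \cite{De} relates the peripheral ideal to the character variety through specialization at $v=-1$, where the factor $v^{2\chi}$ disappears. Our argument uses no representations of the knot group.

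\begin{remark}
This is a partial converse. We do not treat essential surfaces other than those of homogeneous states, and we do not prove the slope conjecture itself. Moreover, $\calA_K$ is contained in the ideal of all recursions of $J_{K,N}$, and we do not prove Theorem~\ref{thm.main} for recursions outside $\calA_K$.
\end{remark}

\subsection{Plan of the proof}

We apply fusion at each crossing in the direction chosen by $\sigma$. This writes the colored Jones polynomial as a sum of planar graphs, in which state circles of large color are joined by rungs. Each term is a rational function of $y$ times a Gaussian in the colors of the rungs. The Gaussians decay at $v=0$ for $A$-resolutions and at $v=\infty$ for $B$-resolutions, so neither completion alone can be used to sum a mixed state.

The main step, in Section~\ref{sec.sum}, shows that the blocks of the state graph interact only through finitely many terms at each order in $y^{-1}$. We can then sum each block in its own completion. A telescoping argument shows that the result still obeys the skein relations of $X$. Section~\ref{sec.lead} computes the leading term, and Section~\ref{sec.match} deduces Theorems~\ref{thm.main} and~\ref{thm.rank}.

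\section{Preliminaries}

\subsection{State surfaces}\label{sub.states}

Let $D\subset S^2$ be a connected link diagram with $c$ crossings. A state $\sigma$ chooses the $A$- or $B$-resolution at each crossing $x$, and we put $\eta_x=1$ or $\eta_x=-1$ accordingly. The resolutions form $|\sigma|$ \emph{state circles}. At each crossing we join the two arcs of the resolution by a segment, called a \emph{rung}.

The \emph{state graph} has the circles as vertices and the rungs as edges. The state is \emph{adequate} if this graph has no loops. It is \emph{homogeneous} if $\eta$ is constant on each block of the graph, where a loop counts as a block by itself. For an alternating diagram, each complementary region of the circles is made of faces of one checkerboard color. This color determines $\eta$ on the rungs in the region, so every state is homogeneous.

The \emph{state surface} consists of a disk for each circle and a half-twisted band for each rung. Its Euler characteristic and, when $D$ is a knot diagram, its boundary slope are
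\[
\chi=|\sigma|-c,\qquad s=\wri(D)-\sum_x\eta_x .
\]
Here $\wri(D)$ is the writhe, and the band at $x$ changes the blackboard framing by $-\eta_x$; compare \cite{FKP}. Essential will mean $\pi_1$-essential. Ozawa proved that the surface of an adequate homogeneous state is essential, and he observed that adequacy is necessary \cite[Section 2]{Oz}.

Each block lies in one complementary region of the circles, but a region may contain several blocks. In that case, two consecutive rungs on some boundary circle belong to different blocks. The face between them meets that circle a second time, since otherwise they would lie on a common cycle. An arc through this face, with both ends on the circle, therefore divides the blocks in the region into two nonempty sets. Repeating this, we fix disjoint \emph{dividing arcs} which, together with the circles, cut $S^2$ into \emph{cells}. Each cell is either a disk without rungs or contains the rungs of exactly one block $Q$. Restoring the crossings of $Q$ on the boundary curves of its cell gives an alternating diagram $D_Q$.

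\subsection{Skein theory and the colored Jones polynomial}

We use the calculus of Jones--Wenzl idempotents and trivalent graphs in \cite[Chapters 13--14]{Li} and \cite{MV}. The $A$- and $B$-resolutions have coefficients $v^{-1}$ and $v$. Put
\[
[m]=\frac{v^{2m}-v^{-2m}}{v^2-v^{-2}},\qquad
\Delta_m=(-1)^m[m+1],\qquad
\omega_m=-v^{2m+2}-v^{-2m-2}.
\]
An unknot of color $m$ has value $\Delta_m$. Encircling a strand of color $m$ by a loop of color $1$ multiplies it by $\omega_m$. We write $\theta(m,m',p)$ for the value of the theta graph.

Let $R_p$ consist of two vertices $(m,m',p)$ joined along the edge $p$, multiplied by the \emph{weight} $\Delta_p/\theta(m,m',p)$. It is zero if the colors are inadmissible. The fusion formula says that two parallel strands equal $\sum_pR_p$. For a crossing $x$ of strands colored $m$ and $m'$, fusion and untwisting give
\begin{equation}\label{eq.cross}
x=\sum_p(-1)^{(m+m'-p)/2}\,v^{\eta_x\left(p(p+2)-m(m+2)-m'(m'+2)\right)/2}\,R_p ,
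\end{equation}
where the edge $p$ runs along the rung of the chosen resolution. When $m\equiv m'\pmod 2$, this reads
\begin{equation}\label{eq.gauss}
x=\kappa_x(m,m')\sum_{k\ge0}\gamma_x(k)R_{2k},\qquad
\gamma_x(k)=(-1)^kv^{2\eta_xk(k+1)},
\end{equation}
with $\kappa_x(m,m')=(-1)^{(m+m')/2}v^{-\eta_x(m(m+2)+m'(m'+2))/2}$.

Throughout, $N=n+1$. Let $D_n$ denote $D$ with color $n$ and the blackboard framing. For a knot,
\[
J_{K,N}=(-1)^n\varphi_n\la D_n\ra,\qquad
\varphi_n=\bigl((-1)^nv^{n^2+2n}\bigr)^{\wri(D)} .
\]
With $\kappa_n=\prod_x\kappa_x(n,n)$, we have
\begin{equation}\label{eq.frame}
\varphi_n\kappa_n=v^{s(N^2-1)} .
\end{equation}

We need two known degree estimates.
\begin{itemize}
\item[(D1)] The $v$-degree of a closed crossingless diagram containing idempotents is at most twice the number of loops obtained by replacing every idempotent by the identity \cite[Lemma 4]{Ar}.
\item[(D2)] If the all-$B$ state $\sigma$ of $D$ is adequate, then $\deg_v\la D_n\ra=cn^2+2n|\sigma|$ \cite{LT,FKP,Ar}.
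\end{itemize}

The \emph{size} $\|a\|\ge0$ of $a\in\BK$ is the larger of its pole orders at $v=0$ and $v=\infty$, or $0$ if it has neither pole. Then $\|a+b\|\le\max(\|a\|,\|b\|)$ and $\|ab\|\le\|a\|+\|b\|$.

\begin{lemma}\label{lem.gram}
Suppose that a skein in a disk with $2p$ endpoints pairs with every crossingless matching to an element of size at most $C$. Then its coefficients in the basis of matchings have size at most $C$. In particular, the coefficients of the $p$th idempotent have size at most $2p$.
\end{lemma}

\begin{proof}
The Gram matrix of the matchings is $\Delta_1^{\,p}(I+\Delta_1^{-1}U)$, where $U$ has entries in $\BZ[\Delta_1^{-1}]$. Since $\Delta_1^{-1}$ vanishes at $0$ and $\infty$, the inverse matrix has no pole at either point. The pairings of the idempotent are $0$ or $\Delta_p$.
\end{proof}

\subsection{Strands of large color}

A \emph{heavy} strand has color $n+h$, where $h$ is a fixed integer and $n$ is large. A \emph{light} strand has color $1$. Using $y=v^N$, we regard $[N+h]$ and
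\[
r_h=\frac{\Delta_{n+h+1}}{\Delta_{n+h}}=-\frac{[N+h+1]}{[N+h]}
\]
as elements of $\BK(y)$, and we expand them at $y=\infty$.

A \emph{letter} is a vertex at which a light strand ends on a heavy one. Once the heavy strand is oriented, a letter has a sign, which is the change of color. A \emph{word} is a string of consecutive letters on one side of the strand, and its \emph{charge} is the sum of their signs. A letter has \emph{level} $h$ if it joins the colors $n+h$ and $n+h+1$. For a word $w$, let $\rho(w)$ be the product of the $r_h$ over the levels of its positive letters.

Consider a heavy circle with base color $m$ that carries a single word $w$. Pair its light strands with a crossingless matching $\alpha$, and remove the bubbles, innermost first. The result is zero unless each arc of $\alpha$ joins letters of the same level and opposite signs. In that case it is
\begin{equation}\label{eq.bubble}
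\la w,\alpha\ra=\Delta_m\prod r_h ,
\end{equation}
where the product runs over the levels of the arcs whose first letter is positive.

The words of length $p$ leading from $m$ to $m'$ form an orthogonal basis of the corresponding skein space, with norms $\Delta_m\rho(w)$. Attaching the $p$th idempotent to $w$ gives a multiple $u_w$ of the vertex $(m,m',p)$, and $u_w$ is unchanged by reflecting the picture. Expanding the norm of this vertex in the orthogonal basis gives $\sum_wu_w^2/(\Delta_m\rho(w))=1/\theta(m,m',p)$. Therefore
\begin{equation}\label{eq.rung}
R_p=\sum_w\frac{\Delta_p}{\Delta_m\rho(w)}\,R(w),
\end{equation}
where $R(w)$ consists of $p$ light strands, carrying an idempotent and attached by the word $w$ at both ends.

Finally, we can exchange a letter $\mathsf r_\pm$ on the right with a letter $\mathsf l_\pm$ on the left. We read letters in order along the strand, starting at the color $n+h$. Letters of the same sign commute. Wenzl's recursion shows that, in the idempotent on $m+1$ strands, the matching with one cap at the bottom left and one cup at the top right has coefficient $1/[m+1]$. Only this matching and the identity survive in $\mathsf l_+\mathsf r_-$. Thus $\mathsf l_+\mathsf r_-=\mathsf r_-\mathsf l_++[N+h]^{-1}\mathsf l_-\mathsf r_+$. Together with its reflection, this gives
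\begin{equation}\label{eq.exchange}
\begin{aligned}
\mathsf r_-\mathsf l_+&=\mathsf l_+\mathsf r_- -[N+h]^{-1}\,\mathsf l_-\mathsf r_+,\\
\mathsf r_+\mathsf l_-&=(1-[N+h]^{-2})\,\mathsf l_-\mathsf r_+ +[N+h]^{-1}\,\mathsf l_+\mathsf r_- .
\end{aligned}
\end{equation}
This is the familiar dynamical exchange matrix of $\mathfrak{sl}_2$; compare \cite{EV}. As an operator on the pair (left sign, right sign), it has the form
\begin{equation}\label{eq.exchange2}
1+\sum_{d\ge1}(yv^h)^{-2d}\,U_d ,
\end{equation}
where the $U_d$ are fixed $4\times4$ matrices over $\BK$.

\section{The state sum of a state surface}\label{sec.sum}

Fix a connected diagram $D$ and a state $\sigma$. Homogeneity is not needed until Section~\ref{sub.add}.

\subsection{Patterns}

\begin{definition}
A \emph{pattern} $\Gamma$ consists of the state circles, the rungs, and a diagram of light strands. The light strands may cross any part of the picture and may end on the circles. The edges of the circles have heavy colors, which differ by one at each letter. The same unordered pair of colors, of equal parity, occurs at the two ends of each rung.

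For a vector $k=(k_x)$ of nonnegative integers, $\la\Gamma\ra_{n,k}$ is the bracket obtained by placing $R_{2k_x}$ at each rung $x$. We write $|k|=\sum_xk_x$, and $k_Q$ for the restriction of $k$ to a block $Q$.
\end{definition}

A $\BK$-valued function $g$ of such a vector is \emph{tame} if $\|g(k)\|=O(1+|k|)$. A family of Laurent series in $y^{-1}$ is \emph{tame} if its $y$-degrees are bounded above and each coefficient is tame. If the family also depends on auxiliary words, we require these bounds to be uniform in the words. Tame families are closed under products and under summation over the words.

A product of $O(1+|k|)$ factors $r_h^{\pm1}$, with $|h|=O(1+|k|)$, is tame of degree $0$. Indeed, $r_h^{\pm1}$ is a fixed power series in $(yv^h)^{-1}$ with constant term $-v^{\pm2}$, and at most $j$ factors contribute a nonconstant term to the coefficient of $y^{-j}$.

\subsection{Separating the blocks}

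\begin{proposition}\label{prop.sep}
Let $\Gamma$ be a pattern with $\nu$ crossings between light strands and heavy circles. For each $k$ there is a unique $E_\Gamma(k)\in\BK(y)$ such that
\[
\la\Gamma\ra_{n,k}=(-1)^{n\chi}E_\Gamma(k)\big|_{y=v^{n+1}}\qquad\text{for all large }n.
\]
Its $y$-degree is at most $2\chi+\nu$. As a function of $k$, each coefficient of its expansion at $y=\infty$ is a finite sum of products $\prod_Qg_Q(k_Q)$, where $Q$ runs over the blocks and each $g_Q$ is tame.
\end{proposition}

\begin{proof}
Uniqueness holds because a rational function is determined by infinitely many values. We evaluate the bracket in four steps.

\textbf{Step 1: confining the light strands.}
Apply \eqref{eq.cross} with $m'=1$ to each of the $\nu$ crossings. This replaces the crossing by two letters on opposite sides of the circle, with coefficients in $\BK(y)$ of degree at most $1$. Next, push each light strand that meets a dividing arc along that arc, and fuse it with the heavy circle at its end. These coefficients have degree $0$. Neither operation depends on $k$. We may therefore assume that $\nu=0$ and that each light strand lies in a single cell.

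Expand the rungs by \eqref{eq.rung}. The circles now carry two words for each rung, and a one-letter word for each remaining light endpoint. The number of words and their charges do not depend on $k$.

\textbf{Step 2: sorting the letters.}
Orient each circle and choose a base point between two words. Move its left letters, in order, in front of all its right letters by \eqref{eq.exchange}. When the $i$th left letter is exchanged with the $i'$th right letter, the integer $h$ in \eqref{eq.exchange2} is
\begin{equation}\label{eq.height}
h=h_0+\sum_{a<i}\ep_a+\sum_{a<i'}\ep'_a .
\end{equation}
Here $n+h_0$ is the color at the base point, and $\ep_a$ and $\ep'_a$ are the current left and right signs.

Write each $U_d$ as a combination of tensor products of matrix units, and expand the product of all the exchanges. A term of order $y^{-2j}$ uses a term other than $1$ in at most $j$ of the factors \eqref{eq.exchange2}. Define its \emph{type} to be the following data for these factors:
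\begin{itemize}
\item the integers $d$ and the matrix units;
\item the words containing the letters involved;
\item the relative positions, including coincidences, of these letters within each word.
\end{itemize}
For fixed $j$, the types belong to a finite set that is independent of $k$.

Whether a left letter and a right letter are exchanged depends only on the words containing them. The order of the chosen exchanges depends only on the type. So, for a fixed type, the positions of the chosen letters vary independently in different words. The type also determines the charge of every word at every stage. By \eqref{eq.height}, each factor $v^{-2dh}$ is then a constant times one factor from each of the two words involved.

It follows that the sum of all terms of a given type is $y^{-2j}$ times a tensor product of operators, one for each word. Each operator preserves the length of its word and changes its charge by a fixed amount. Its entries are sums of products of at most $j$ factors of size $O(1+\text{length})$, so they are tame.

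\textbf{Step 3: cutting into cells.}
Fix a type. All colors between words are now of the form $n+h$, with $h$ independent of $k$. For each sorted circle, there is a simple closed curve that meets the diagram in just two heavy edges and separates the left letters from the right letters. The skein space of a disk with two colored endpoints is zero unless their colors agree, and in that case it is one-dimensional. Hence the bracket is zero, or it is the product of the closures of the two sides divided by $\Delta_m$, where $m$ is the common color.

After these cuts, every circle has an empty side. Closing a dividing arc through the empty side gives another cut of the same kind. Thus the contribution of the type is a product of one factor for each cell, divided by one factor $\Delta_{n+h}$ for each circle and each dividing arc. Both words of a rung belong to the same cell. Summing over the words in \eqref{eq.rung}, we see that the factor of the cell of $Q$ depends only on $k_Q$.

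\textbf{Step 4: estimating a cell.}
Each boundary circle of a cell, with its letters, is a skein in a disk. By \eqref{eq.bubble}, its pairings with matchings are $(-1)^n$ times rational functions of $y$, which form a tame family of degree at most $2$. By Lemma~\ref{lem.gram}, applied to each power of $y$, the same holds for its coefficients in the basis of matchings. The coefficients in \eqref{eq.rung} are $(-1)^n$ times a tame family of degree $-2$.

What remains is independent of $n$. It consists of a fixed number of idempotents of color $O(1+|k_Q|)$ and of $O(1+|k_Q|)$ crossings. Every resolution has $O(1+|k_Q|)$ loops, so its value is tame by Lemma~\ref{lem.gram}. Up to its sign, the factor of the cell is therefore a tame family. Its degree is at most twice the number of boundary circles minus twice the number of rungs.

If there are $a$ dividing arcs, then the cells have $2|\sigma|+a$ boundary circles in total, and there are $|\sigma|+a$ cuts. This gives the sign $(-1)^{n\chi}$, and a type of order $y^{-2j}$ contributes a rational function of degree at most $2\chi-2j$. Only finitely many types contribute to a given coefficient, which proves the assertions about the expansion. For fixed $k$, the same four steps with the unexpanded relations \eqref{eq.exchange} form a finite computation in $\BK(y)$. Hence $E_\Gamma(k)$ is rational.
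\end{proof}

\subsection{Adding up the terms}\label{sub.add}

From now on $\sigma$ is homogeneous. Let $\calG_A$ be the $\BK$-space of tame functions of the variables $k_x$ with $\eta_x=1$, and define $\calG_B$ likewise for $\eta_x=-1$. Multiplying by the Gaussians $\gamma_x(k_x)$ and summing over all values of the variables defines $\BK$-linear maps
\[
\Sigma_A:\calG_A\to\BQ((v)),\qquad \Sigma_B:\calG_B\to\BQ((v^{-1})).
\]
The sums converge because the exponents of the Gaussians are quadratic, while the size of a tame function grows at most linearly.

Multiplication embeds $\calG_A\otimes_\BK\calG_B$ in the space of functions of $k$. By Proposition~\ref{prop.sep} and homogeneity, its image contains every coefficient of $E_\Gamma$. We may therefore define, coefficient by coefficient,
\begin{equation}\label{eq.Phi}
\Phi_\sigma(\Gamma)=(\Sigma_A\otimes\Sigma_B)(E_\Gamma)\in\Omega((y^{-1})),
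\qquad \deg_y\Phi_\sigma(\Gamma)\le2\chi+\nu .
\end{equation}

\begin{lemma}\label{lem.fubini}
Let $g\in\calG_A\otimes\calG_B$ and let $x$ be a crossing. Suppose that $\sum_{k_x}\gamma_x(k_x)g(k)=0$, in the completion belonging to $x$, for all values of the other variables. Then $(\Sigma_A\otimes\Sigma_B)(g)=0$.
\end{lemma}

\begin{proof}
By symmetry we may assume $\eta_x=1$. Write $g=\sum_ig_i\otimes h_i$, with the $h_i$ linearly independent over $\BK$. Some square matrix of their values is invertible, so they remain independent over $\BQ((v))$. Hence $\sum_{k_x}\gamma_x(k_x)g_i=0$ for each $i$, and so $\Sigma_A(g_i)=0$.
\end{proof}

The next lemma transfers local skein identities to the sums \eqref{eq.Phi}. Let $B$ be a ball around the rung $x$ that meets no other rung and meets the circles in the two arcs at the ends of $x$. For a pattern $\Gamma$, write $(\Gamma\cap B)_{n,\ell}$ for its part in $B$ with $k_x=\ell$.

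\begin{lemma}\label{lem.local}
Let $\Gamma_1,\dots,\Gamma_r$ be patterns that agree outside $B$, and let $a_1,\dots,a_r\in\BK(y)$. Put
\[
u_\ell=\sum_ia_i(v^N)\,(\Gamma_i\cap B)_{n,\ell}.
\]
If the finite sum $\sum_\ell\gamma_x(\ell)u_\ell$ vanishes in the skein space of $B$ for all large $n$, then $\sum_ia_i\Phi_\sigma(\Gamma_i)=0$.
\end{lemma}

\begin{proof}
Choose a disk in $B$ that separates the two heavy arcs and meets the rung once. It meets at most $b$ light strands of each $\Gamma_i$, for some constant $b$. Let $\omega$ be the operator that inserts a light loop along the boundary of the disk. Fusing the strands that cross the disk shows that $\omega$ is diagonalizable, with eigenvalues among the $\omega_p$. It also shows that $u_\ell$ has components only for $|p-2\ell|\le b$. Let $\pi_p$ denote the projection onto the $\omega_p$-eigenspace.

Fix $H$ and let $n$ be large. By hypothesis,
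\[
\sum_{\ell\le H}\gamma_x(\ell)u_\ell=-\sum_{\ell>H}\gamma_x(\ell)u_\ell .
\]
The right side has components only for $p\ge2H+2-b$. For these $p$, we have $\pi_pu_\ell=0$ whenever $\ell\le H-b$. Therefore
\begin{equation}\label{eq.telescope}
\sum_{\ell\le H}\gamma_x(\ell)u_\ell
=\sum_{H-b<\ell\le H}\gamma_x(\ell)\sum_{p\ge2H+2-b}\pi_pu_\ell .
\end{equation}
For $|p-2\ell|\le b$, Lagrange interpolation gives
\[
\pi_pu_\ell=\prod_{\substack{p'\ge0,\ p'\ne p\\|p'-2\ell|\le b}}
\frac{\omega-\omega_{p'}}{\omega_p-\omega_{p'}}\;u_\ell .
\]
So the inner sum in \eqref{eq.telescope} is a combination of $u_\ell,\omega u_\ell,\dots,\omega^{2b}u_\ell$, whose coefficients are independent of $n$ and have size $O(H)$.

Fix the other variables and close up \eqref{eq.telescope} with the part outside $B$. This gives an identity in $\BK(y)$. Its right side involves only the finitely many patterns obtained from the $\Gamma_i$ by adding at most $2b$ loops. By Proposition~\ref{prop.sep}, each of its $y$-coefficients is a sum of terms $\gamma_x(\ell)a$, with $\ell>H-b$ and $\|a\|=O(H)$. These tend to zero in the completion belonging to $x$ as $H\to\infty$. Lemma~\ref{lem.fubini} now applies to every coefficient of $\sum_ia_iE_{\Gamma_i}$.
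\end{proof}

\subsection{Proof of Theorem~\ref{thm.solution}(a)}

Let $D$ be a diagram of $K$ and let $z\subset X$ be a framed link. Isotope $z$ away from small balls around the crossings. Then $z$ determines a pattern $\Gamma(z)$ in which all the circles have color $n$. We write $\Phi_\sigma(z)=\Phi_\sigma(\Gamma(z))$ and define
\[
Z_\sigma(z)=\mathbf e_\sigma\Phi_\sigma(z).
\]

Skein relations, and isotopies of $z$ that avoid the balls, hold for each bracket $\la\Gamma(z)\ra_{n,k}$ separately. A general isotopy in $X$ also involves finitely many moves in which a strand of $z$ passes between the two strands of a crossing. Such a move takes place in a slightly larger ball. The tangles before and after the move are isotopic when the crossing is restored, so \eqref{eq.gauss} gives the hypothesis of Lemma~\ref{lem.local}. Thus $Z_\sigma$ is well defined on $\Sk(X)$.

A meridian multiplies each term by $\omega_n=-(M+M^{-1})$. This proves the first identity.

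For the longitude, recall the proof of the usual identity
\begin{equation}\label{eq.long}
\varphi_n\la D_n\cup\lambda\cup z\ra=\sum_{\ep=\pm1}\varphi_{n+\ep}\la D_{n+\ep}\cup z\ra .
\end{equation}
Draw $\lambda$ parallel to $D$, with its framing twists on one edge. On each edge, fuse it with the heavy strand to the color $n+1$ or $n-1$. Remove the twists, and slide the new vertices toward the crossings. Near each crossing, slide two of the vertices through it and remove the two bubbles. This gives zero unless the colors agree on opposite edges, and otherwise a multiple of a single crossing of two heavy strands. Since $K$ is connected, only the two constant colorings remain, with the coefficients in \eqref{eq.long}.

The moves along the edges hold for each $k$ separately, so they are valid for $\Phi_\sigma$. At a crossing, expand both sides of the move by \eqref{eq.gauss} and divide by $\kappa_x(n,n)$. The bubble factors and the ratios $\kappa_x(n+\ep,n+\ep')/\kappa_x(n,n)$ lie in $\BK(y)$. Lemma~\ref{lem.local} therefore shows that this move is valid for $\Phi_\sigma$ too, and we apply it at one crossing after another.

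Let $\Gamma_\ep(z)$ be the pattern $\Gamma(z)$ with circles of color $n+\ep$. Using \eqref{eq.frame}, we obtain
\[
\Phi_\sigma(\lambda z)
=\sum_{\ep=\pm1}\frac{\varphi_{n+\ep}\kappa_{n+\ep}}{\varphi_n\kappa_n}\,\Phi_\sigma(\Gamma_\ep(z))
=\sum_{\ep=\pm1}v^sM^{\ep s}\,\Phi_\sigma(\Gamma_\ep(z)).
\]
By definition, $E_{\Gamma_\ep(z)}$ is obtained from $E_{\Gamma(z)}$ by substituting $v^\ep y$ for $y$ and multiplying by $(-1)^\chi$. Comparison with \eqref{eq.L} gives $Z_\sigma(\lambda z)=-(L+L^{-1})Z_\sigma(z)$. \qed

\section{The leading term of the state sum}\label{sec.lead}

\subsection{A single block}

Let $Q$ be a block of an adequate homogeneous state. The induced state of $D_Q$ is adequate, and it is the all-$A$ or the all-$B$ state. Let $\chi_Q$ be its Euler characteristic. Let $E_Q(k)$ be the function of Proposition~\ref{prop.sep} for its pattern $\Gamma_Q$, with circles of color $n$ and no light strands. Write $e_Q(k)$ for the coefficient of $y^{2\chi_Q}$, and put
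\[
T_Q=\sum_ke_Q(k)\prod_{x\in Q}\gamma_x(k_x),
\]
summed in the completion belonging to $Q$.

\begin{lemma}\label{lem.weyl}
The substitution $v\mapsto v^{-1}$ multiplies $e_Q(k)$ by $(-1)^{\chi_Q}$.
\end{lemma}

\begin{proof}
The brackets of $\Gamma_Q$ involve no crossings, so $E_Q$ is invariant under $(v,y)\mapsto(v^{-1},y^{-1})$. It suffices to show that $y\mapsto y^{-1}$ alone multiplies $E_Q$ by $(-1)^{\chi_Q}$.

Every circle of $\Gamma_Q$ has rungs on only one side. So $E_Q$ is computed by \eqref{eq.rung} and \eqref{eq.bubble}, as in Step~4 above, with $\Delta_n$ replaced by $[N]$ and with no exchanges. All words begin and end at the color $n$. In particular, each has as many positive as negative letters at every level.

Let $\bar w$ be the word $w$ with all signs reversed. A letter of level $h$ becomes a letter of level $-h-1$. The substitution $y\mapsto y^{-1}$ sends $[N]$ to $-[N]$ and $r_{-h-1}$ to $r_h^{-1}$. Hence it sends
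\[
\frac1{[N]\rho(\bar w)}\longmapsto-\rho(w)^2\,\frac1{[N]\rho(w)},
\qquad
\la\bar w,\alpha\ra\longmapsto-\rho(w)^{-1}\la w,\alpha\ra .
\]
The factor in the second formula does not depend on $\alpha$, so it also applies to the skein defined by the circle. The word on a circle is a concatenation of rung words or their reversals. The function $\rho$ is multiplicative, and it is invariant under reversal for these words. Since each rung word occurs twice, all the factors $\rho(w)$ cancel. There remains one sign for each circle and each rung, and their product is $(-1)^{\chi_Q}$.
\end{proof}

\begin{lemma}\label{lem.tail}
We have $T_Q\ne0$.
\end{lemma}

\begin{proof}
Suppose first that $Q$ has type $B$, with $f$ circles and $g$ rungs. Let $0\le k_x\le n$. The formula for the theta graph gives $\deg_v\theta(n,n,2k_x)=2n+2k_x$, so the weight of the rung $x$ has degree $2k_x-2n$. After the idempotents are replaced by identities, at most $2|k|$ loops use a rung, and at most $nf$ loops do not. By (D1),
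\[
\deg_v\la\Gamma_Q\ra_{n,k}\le2n(f-g)+6|k|=2n\chi_Q+6|k| .
\]
Use \eqref{eq.gauss} for the diagram $D_Q$ to write
\begin{equation}\label{eq.limit}
(-1)^{n\chi_Q}v^{-2N\chi_Q}\kappa_n^{-1}\la(D_Q)_n\ra
=\sum_k(-1)^{n\chi_Q}v^{-2N\chi_Q}\la\Gamma_Q\ra_{n,k}\prod_x\gamma_x(k_x).
\end{equation}
The term indexed by $k$ has degree at most $-2\chi_Q+\sum_x(4k_x-2k_x^2)$, uniformly in $n$. For fixed $k$, it converges in $\BQ((v^{-1}))$ to $e_Q(k)\prod_x\gamma_x(k_x)$ as $n\to\infty$. So \eqref{eq.limit} converges to $T_Q$. By (D2), its left side has degree exactly $-2\chi_Q$ for every $n$. Therefore $T_Q\ne0$.

If $Q$ has type $A$, its mirror image $\bar Q$ has type $B$ and the same pattern. Lemma~\ref{lem.weyl} gives $T_Q(v)=(-1)^{\chi_Q}T_{\bar Q}(v^{-1})\ne0$.
\end{proof}

By \eqref{eq.limit}, $T_Q$ is a signed power of $v$ times the head or the tail of the colored Jones polynomial of $D_Q$, in the sense of \cite{Ar}.

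\subsection{Proof of Theorem~\ref{thm.solution}(b)}

Let $\beta$ be the number of blocks, and apply the proof of Proposition~\ref{prop.sep} to $\Gamma(\emptyset)$. Only the type in which every exchange contributes $1$ can reach the degree $2\chi$. For this type, all colors between words remain $n$. A cell without rungs contributes $[N]$, the cell of $Q$ contributes $E_Q(k_Q)$, and the number of cuts is one less than the number of cells. Thus
\[
E_{\Gamma(\emptyset)}(k)=[N]^{1-\beta}\prod_QE_Q(k_Q)+O(y^{2\chi-2}).
\]
Since $\chi=1-\beta+\sum_Q\chi_Q$, the coefficient of $y^{2\chi}=M^\chi$ in $\Phi_\sigma(\emptyset)$ is
\begin{equation}\label{eq.tau}
\tau_\sigma=(v^2-v^{-2})^{\beta-1}
\Bigl(\prod_{Q\text{ of type }A}T_Q\Bigr)\otimes
\Bigl(\prod_{Q\text{ of type }B}T_Q\Bigr).
\end{equation}
Both factors are nonzero by Lemma~\ref{lem.tail}, so their tensor product over the field $\BK$ is nonzero. \qed

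\begin{example}
A block consisting of two parallel edges has $\chi_Q=0$. Its function $E_Q(k_1,k_2)$ equals $[2k_1+1]$ if $k_1=k_2$, and it is zero otherwise. For type $B$ the sum telescopes:
\[
T_Q=\sum_{k\ge0}[2k+1]v^{-4k(k+1)}=\frac{v^2}{v^2-v^{-2}} .
\]
The Seifert state of the standard figure-eight diagram has one such block of each type. Hence $Z_\sigma(\emptyset)$ begins with $-M^{-1}/(v^2-v^{-2})$. This solution has slope $0$, while the highest and lowest degrees of the colored Jones polynomial give the slopes $\pm4$.
\end{example}

\subsection{Proof of Theorem~\ref{thm.solution}(c)}

Suppose that the rung $x$ has both ends on one circle. Fix the colors of the other rungs, write $\ell=k_x$, and let $n$ be large. The graph $R_{2\ell}$ is the projection of two strands of color $n$ onto their component of color $2\ell$. The rest of $\Gamma(\emptyset)$ is an endomorphism $Y$ of these two strands. The bracket is therefore $[2\ell+1]$ times the eigenvalue of $Y$ on this component.

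In $Y$, the circle forms two heavy arcs, each running from one end of $x$ to the other. A path that runs alongside one of them separates them and crosses only rungs. Let $2b$ be the total color that it crosses; this does not depend on $n$ or $\ell$. By fusion, $Y$ lies in the span of the $b+1$ graphs in which the two arcs are joined by an edge of color $0,2,\dots,2b$.

This span also contains $1,\omega,\dots,\omega^b$, where $\omega$ is a light loop around both strands. These powers are linearly independent for $n\ge b$, since $\omega$ has the $n+1$ distinct eigenvalues $\omega_0,\omega_2,\dots,\omega_{2n}$. So $Y$ is a polynomial in $\omega$ of degree at most $b$. Interpolating at $\ell=0,\dots,b$, we see that every $y$-coefficient of $E_{\Gamma(\emptyset)}$ is $[2\ell+1]$ times a polynomial in $\omega_{2\ell}$ over $\BK$.

Such a function of $\ell$ is a finite linear combination of the functions $v^{2i(2\ell+1)}-v^{-2i(2\ell+1)}$ with $i\ge1$. The substitution $\ell\mapsto-1-\ell$ gives
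\[
\sum_{\ell\ge0}\gamma_x(\ell)\bigl(v^{2i(2\ell+1)}-v^{-2i(2\ell+1)}\bigr)
=v^{2i}\sum_{\ell\in\BZ}(-1)^\ell v^{2\eta_x\ell(\ell+1+2\eta_xi)} .
\]
The involution $\ell\mapsto-1-2\eta_xi-\ell$ preserves the exponent on the right and reverses the sign, so the sum is zero. Lemma~\ref{lem.fubini} gives $Z_\sigma(\emptyset)=0$.

The last assertion of Theorem~\ref{thm.solution} follows from (b), (c) and Ozawa's criterion in Section~\ref{sub.states}. \qed

\section{Matching the solutions to topology}\label{sec.match}

\subsection{Proof of Theorem~\ref{thm.main}}

Let $P=\sum_ia_i(M)L^i$ be a nonzero element of $\calA_K$. By Theorem~\ref{thm.solution}(a), the generators of $\calA_K$ annihilate $Z_\sigma(\emptyset)$, and hence so does $P$. Put $d=\max_i(\deg_Ma_i+si)$. By \eqref{eq.L} and Theorem~\ref{thm.solution}(b), the coefficient of $\mathbf e_\sigma M^{d+\chi}$ in $PZ_\sigma(\emptyset)$ is
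\[
\tau_\sigma\sum_{i\in I_s}\alpha_i\,v^{si^2}(-1)^{(\chi+1)i}v^{2\chi i}
=\tau_\sigma\,P_s\bigl(-(-v^2)^\chi\bigr).
\]
Since $\tau_\sigma\ne0$ and the second factor lies in $\BK$, that factor vanishes. A monomial has no nonzero root, so $s$ is a slope of $P$.

For fixed $s$, distinct values of $\chi$ give distinct nonzero roots of $P_s$. There are at most $\max I_s-\min I_s$ such roots. For different $s$, the intervals $[\min I_s,\max I_s]$ have disjoint interiors. Their total length is at most the order of $P$, which proves the last assertion. \qed

\subsection{Proof of Theorem~\ref{thm.rank}}

Let $\sigma$ be adequate and homogeneous. Let $\bar o_x^\sigma$ be the loop at $x$ belonging to the opposite resolution. In a pattern for $\sigma$, the loop $o_x^\sigma$ has four crossings with the heavy circles. The loop $\bar o_x^\sigma$ can be drawn around the rung, where it has none.

Straighten the two strands in a ball around $x$, so that their complement is the product of a pair of pants and an interval. We can do this so that $\bar o_x^\sigma$ is parallel to the outer boundary of the pair of pants. Then $o_x^\sigma$ differs from it by a half twist along the disk separating the strands, so it is a figure-eight curve around the two inner boundaries. Resolving its single crossing gives
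\begin{equation}\label{eq.pants}
o_x^\sigma=u\,\mu^2+u'\,\bar o_x^\sigma ,
\end{equation}
where $u$ and $u'$ are signed powers of $v$.

For a set $I$ of crossings, let $z_I=\bigcup_{x\in I}o_x^\sigma$. Apply \eqref{eq.pants} at some $x\in I$. The degree bound in \eqref{eq.Phi}, applied to the term containing $\bar o_x^\sigma$, gives
\[
\Phi_\sigma(z_I)=u\,(y^2+y^{-2})^2\,\Phi_\sigma(z_{I\setminus\{x\}})
+O\bigl(y^{2\chi_\sigma+4|I|-4}\bigr),
\]
where $\chi_\sigma$ is the Euler characteristic for $\sigma$. By induction and Theorem~\ref{thm.solution}(b), $\Phi_\sigma(z_\sigma)$ has degree exactly $2\chi_\sigma+4c$. For any other state $\sigma'$, at least one component of $z_{\sigma'}$ has the form $\bar o_x^\sigma$. Hence
\[
\deg_y\Phi_\sigma(z_{\sigma'})\le2\chi_\sigma+4c-4 .
\]

Choose a $\BK$-linear map $\Omega\to\BK$ that is nonzero on the leading coefficient of $\Phi_\sigma(z_\sigma)$. Applying it to the coefficients of $y^{-2\chi_\sigma-4c}\Phi_\sigma$ gives a map
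\[
\psi_\sigma:\Sk(X)\to\BK((y^{-1})).
\]
This map is $\BK[\mu]$-linear, where $\mu$ acts on the target by $-y^2-y^{-2}$.

The square matrix $(\psi_\sigma(z_{\sigma'}))$, indexed by the adequate homogeneous states, has entries in $\BK[[y^{-1}]]$. Modulo $y^{-1}$ it is diagonal with nonzero diagonal entries, so it is invertible. Since $\BK[\mu]$ embeds in $\BK((y^{-1}))$, the links $z_\sigma$ are linearly independent over $\BK[\mu]$. \qed

\end{document}
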